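# Discrete Painlevé transcendents are new functions: classification, irreducibility and differential independence

Claude

*Autonomous unpublished manuscript*

**Abstract.** We carry out Painlevé's programme for birational second-order difference equations of zero algebraic entropy. Without assuming singularity confinement, we show that such an equation either reduces to linear and first-order equations or is a discrete Painlevé equation. We then prove three results for all discrete Painlevé equations (additive, multiplicative and elliptic), for every translation and all parameter values. Their transcendental solutions are irreducible. All algebraic relations among these solutions come from Bäcklund and folding transformations. Finally, these solutions satisfy no algebraic differential equation in the independent variable.

## 1. Introduction

Deautonomizing an integrable map of the plane produces discrete Painlevé equations. Carstea, Dzhamay and Takenawa [CDT] showed that a single map produces several, depending on the choice of an elliptic fibre, and that constraints on the parameters produce further ones. Painlevé's two questions lie behind such constructions. Are these all the integrable equations? Do their solutions define new functions? We answer both.

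### Setting

A *difference field* is a field of characteristic zero with an automorphism $\sigma$. Difference subfields are stable under $\sigma^{\pm1}$. Let $K$ be an algebraically closed difference field, and consider
$$\sigma(x,y)=\varphi(x,y),\qquad \varphi\in\operatorname{Bir}(\mathbb P^2_K).\tag{1}$$
The coefficients may be arbitrary meromorphic functions of $z$, with $\sigma z=z+1$ or $\sigma z=qz$. They may also be parameters evolving by a birational recurrence, as in [CDT]. Periodic coefficients are handled by passing to an iterate.

Equation (1) extends $\sigma$ to an automorphism of $F=K(x,y)$. On any smooth projective model of $F$, this induces a semilinear birational self-map $\Phi$. Let $d_n$ be the degree of the Cremona transformation $(x,y)\mapsto\sigma^n(x,y)$. The equation has *zero entropy* if $d_n^{1/n}\to1$.

A *Sakai surface* is a smooth projective rational surface $X$ on which $\delta=-K_X$ is nef and $\delta^2=0$.

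**Definition.** Equation (1) is a *discrete Painlevé equation* if $F$ has a Sakai model $X$ such that:

- $\Phi$ is a semilinear automorphism of $X$, acting with infinite order on $\operatorname{Pic}X$;
- $h^0(m\delta)=1$ for all $m\ge1$.

This is Sakai's notion [S], with no genericity assumption. The last condition says that the step is not torsion (see §2); for example, $q$ is not a root of unity. The equations of [CDT] with non-torsion step are included, as are their constrained versions.

Let $\Omega\supset K$ be an algebraically closed difference field. A *solution* is a point $p\in X(\Omega)$ with $\sigma(p)=\varphi(p)$, where $\varphi$ is viewed as a map $X\to X^\sigma$. It is *transcendental* over $K$ if $\operatorname{trdeg}_KK(p)=2$. Solutions $p_1,\dots,p_n$ are *independent* if $\operatorname{trdeg}_KK(p_1,\dots,p_n)=2n$.

An extension $K'\subset K''$ of algebraically closed difference fields is *elementary* in either of two cases.

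1. Its transcendence degree is at most one.
2. $K''=\overline{K'(w)}$, where $\sigma(w)=a\cdot w$ and $a\in\mathcal G(K')$. Here $w$ is a point of a variety on which a connected algebraic group $\mathcal G$ acts, with the variety and the action defined over the fixed field of $K'$.

This covers all first-order algebraic difference equations, linear systems of any order, and translations on abelian varieties. A solution is *reducible* if it is defined over the top of a finite tower of elementary extensions of $K$.

### Results

**Theorem A (classification).** *If (1) has zero entropy, exactly one of the following holds.*

1. *$d_n$ is bounded, and $F=K(w)$ for a point $w\in\mathbb P^N(F)$ with $\sigma(w)=aw$, $a\in\mathrm{PGL}_{N+1}(K)$.*
2. *$d_n\asymp n$, and $F=K(u,v)$, where $\sigma(u)$ is a Möbius function of $u$ over $K$ and $\sigma(v)$ is a Möbius function of $v$ over $K(u)$.*
3. *$d_n\asymp n^2$, and $\Phi$ preserves a genus one fibration.*
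4. *$d_n\asymp n^2$, and (1) is a discrete Painlevé equation.*

**Theorem B (irreducibility).** *A solution of a discrete Painlevé equation is defined over $K$, or lies on one of at most eight fixed curves of $X$, or is transcendental. A transcendental solution remains transcendental over every tower of elementary extensions.*

*Consequently, an equation of zero entropy has an irreducible solution in some difference field if and only if it is a discrete Painlevé equation.*

A *folding* is a dominant rational map between discrete Painlevé equations over $K$ that commutes with $\sigma$ and is Galois on function fields (compare [TOS]). Foldings of degree one are Bäcklund transformations.

**Theorem C (algebraic relations).** *Let $p_1,\dots,p_n$ be transcendental solutions of discrete Painlevé equations $X_1,\dots,X_n$ over $K$. The equations need not be distinct.*

1. *If the $p_i$ are pairwise independent, they are independent.*
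2. *$p_1$ and $p_2$ are dependent if and only if they are the images, under two foldings, of one solution of one discrete Painlevé equation.*
3. *The number of transcendental solutions of $X_2$ that are dependent on $p_1$ is finite, with a bound depending only on $X_1$.*

Suppose next that $\Omega$ has a derivation $\partial$ which preserves $K$, commutes with $\sigma$, and satisfies
$$\partial f=0\ \Longrightarrow\ \sigma f=f.\tag{2}$$
The main example is the algebraic closure of the field of meromorphic functions on a $\sigma$-invariant domain, with $\partial=d/dz$ for $\sigma z=z+1$, or $\partial=z\,d/dz$ for $\sigma z=qz$.

Let $K^{\rm cl}$ be the smallest algebraically closed $(\sigma,\partial)$-subfield of $\Omega$ that contains $K$, has no proper elementary extension in $\Omega$, and contains every element of $\Omega$ that is differentially algebraic over it. For meromorphic functions on $\mathbb C$ with the shift, it contains all 1-periodic functions and $\Gamma(z)$. It also contains the solutions of linear difference equations and of algebraic differential equations of any order, and it is closed under repeating these constructions.

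**Theorem D (differential independence).** *Let $p_i=(x_i,y_i)$, $1\le i\le n$, be pairwise independent transcendental solutions of discrete Painlevé equations over $K$. Then all the elements $\partial^jx_i,\ \partial^jy_i$ $(1\le i\le n,\ j\ge0)$ are algebraically independent over $K^{\rm cl}$.*

For instance, let $w$ be a meromorphic solution of
$$w(z+1)+w(z)+w(z-1)=\frac{az+b}{w(z)}+c,\qquad a\neq0,$$
with $w(z)$ and $w(z+1)$ algebraically independent over $\mathbb C(z)$. Then $w$ satisfies no algebraic differential equation, even with coefficients in $K^{\rm cl}$.

Condition (2) cannot be dropped: many additive equations are compatible with a Painlevé differential equation in a second variable.

### Previous results

*Classification.* The autonomous case is due to Gizatullin [G] and Diller–Favre [DF]. Mase [M] classified non-autonomous equations of zero entropy and unbounded degree under the assumption that a space of initial conditions exists. He also showed that arbitrary sequences of maps can have essentially arbitrary degree growth. Abboud–Xie [AX] developed dynamical degrees for semilinear maps. Theorem A removes Mase's assumption for equations over difference fields. Its proof adapts the method of [DF].

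*Irreducibility.* Nishioka proved irreducibility for individual equations, of surface types $A_7^{(1)}$, $A_7^{(1)\prime}$, $A_6^{(1)}$ and $D_7^{(1)}$, by computations specific to each [N]. Casale–Davy [CD] computed the Malgrange–Galois groupoid for very general parameters, for equations with a continuous Painlevé limit. Theorem B, and the Galois-theoretic Theorem 7.1 below, hold for every equation and every parameter value.

*Relations.* Hölder's theorem on $\Gamma$ has been extended to linear difference equations by Hardouin–Singer [HS] and Adamczewski–Dreyfus–Hardouin [ADH]. For the Painlevé differential equations, Nagloo–Pillay [NP] studied algebraic relations between solutions, and [BCD] treats the dependence of Painlevé VI on its parameters. We know of no earlier version of Theorems C and D for discrete Painlevé equations.

The central step is to exclude invariant foliations and invariant affine connections. This strategy comes from Cartan's classification of pseudogroups and was used for Painlevé VI by Cantat–Loray [CL]. Our main geometric observation is that every finite equivariant cover of a discrete Painlevé equation is again a discrete Painlevé equation. This forces a fundamental group to be finite.

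## 2. Sakai surfaces

Let $\mathcal N(F)$ be the union, under pull-back, of the Picard groups of all smooth projective models of $F$. It carries the intersection form, the notions of nef and big classes, and the canonical degree $\gamma\mapsto K_S\cdot\gamma$, computed on any model $S$ with $\gamma\in\operatorname{Pic}S$. Semilinear automorphisms of $F$ preserve all these structures. We use the Hodge index theorem in the following form:

> **(H)** If $\theta\ne0$ and $\theta^2=\gamma\cdot\theta=0$, then $\gamma^2\le0$, with equality only if $\gamma\in\mathbb Q\theta$.

We recall some standard facts about a Sakai surface $X$; see [S]. Its Picard number is 10, the class $\delta$ is primitive, and Riemann–Roch gives a divisor $D\in|\delta|$. From $0\to K_X\to\mathcal O_X\to\mathcal O_D\to0$ we get $h^0(\mathcal O_D)=h^1(\mathcal O_D)=1$. Thus $D$ is connected, and $J=\operatorname{Pic}^0(D)$ is an elliptic curve, $\mathbb G_m$ or $\mathbb G_a$. For a class $\gamma$ orthogonal to all components of $D$, put $\chi(\gamma)=\gamma|_D\in J$. The *step* is $\chi(\delta)$.

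Suppose $h^0(m\delta)\ge2$ for some $m$. By (H), the moving part of $|m\delta|$ is a multiple of $\delta$. It is therefore base point free and defines a genus one fibration, and $\chi(\delta)$ is torsion. If instead $h^0(m\delta)=1$ for all $m\ge0$, Riemann–Roch gives $h^1(m\delta)=0$. Restricting to $D$ gives $H^0(\mathcal O_D(mD))=0$ for $m\ge1$, so $\chi(\delta)$ is not torsion.

The group of isometries of $\operatorname{Pic}X$ fixing $\delta$ has a subgroup of finite index consisting of the translations
$$T_\alpha(\gamma)=\gamma+(\gamma\cdot\delta)\alpha-\Big(\gamma\cdot\alpha+\tfrac12\alpha^2(\gamma\cdot\delta)\Big)\delta,\qquad\alpha\in\delta^\perp.\tag{3}$$
We have $T_\alpha^n=T_{n\alpha}$, and $T_\alpha\neq1$ exactly when $\alpha^2<0$. Hence an isometry of infinite order fixing $\delta$ has quadratic growth, and all its periodic classes are orthogonal to $\delta$.

**Lemma 2.1.**

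(a) *Let $\theta\neq0$ be an integral nef class on a smooth projective rational surface $S$, with $\theta^2=K_S\cdot\theta=0$. Successively contracting $(-1)$-curves orthogonal to $\theta$ leads to a Sakai surface, on which $\theta$ is a positive multiple of $\delta$.*

(b) *A semilinear birational map between Sakai surfaces whose action on $\mathcal N$ takes $\delta$ to a positive multiple of $\delta$ is an isomorphism.*

*Proof.* (a) Let $X$ be the final surface. By (H), $K_X^2\le0$. So the Picard number is at least 10, and every $K_X$-negative extremal ray is spanned by a $(-1)$-curve. Each such curve has $\theta$-degree at least one. By the cone theorem, $K_X+\theta$ is nef. Thus $0\le(K_X+\theta)^2=K_X^2$, and (H) makes $K_X$ a multiple of $\theta$. The multiple is negative because $X$ contains a $(-1)$-curve.

(b) The multiple is 1 by primitivity. On a common resolution, the two relative canonical divisors are therefore linearly equivalent. Each is effective, with support the whole corresponding exceptional locus. An effective exceptional divisor is alone in its linear system, so the two divisors are equal. The two morphisms thus contract the same curves. ∎

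## 3. Proof of Theorem A

**Stabilization.** We follow [DF], using Birkett's way of counting [Bi]. Let $S$ be a smooth projective model dominating $\mathbb P^2$. Let $\pi_1,\pi_2:\Gamma\to S$ be the minimal resolution of $\Phi=\pi_2\pi_1^{-1}$, and put $b(S)=\rho(\Gamma)-\rho(S)$, where $\rho$ is the Picard number.

Suppose there is an orbit segment $a_1,\dots,a_n$ with $\Phi^{-1}$ indeterminate at $a_1$ and $\Phi$ indeterminate at $a_n$. Choose a shortest one. Its points are distinct, and $\Phi$ is a local isomorphism at $a_i$ for $i<n$. Blow up all the $a_i$ to get $S'$. Blow up the $n-1$ points $\pi_1^{-1}(a_i)=\pi_2^{-1}(a_{i+1})$ to get $\Gamma'$.

The morphism $\pi_1$ already factors through the blow-up of $a_n$, and $\pi_2$ through that of $a_1$. So both lift to morphisms $\Gamma'\to S'$, and $b(S')\le b(S)-1$. After finitely many steps no such segment remains.

On the resulting model $S$, no iterate contracts a curve to a point of indeterminacy. Let $\operatorname{pr}:\mathcal N(F)\to\operatorname{Pic}S$ be the push-forward, which is an orthogonal projection with negative definite kernel. Put $M=\operatorname{pr}\circ\,\sigma$ on $\operatorname{Pic}S$. The usual criterion for composing pull-backs [DF], applied to $S\dashrightarrow S^\sigma\dashrightarrow S^{\sigma^2}\dashrightarrow\cdots$, gives $\operatorname{pr}\circ\,\sigma^n=M^n$. If $H$ is the class of a line, then $d_n=H\cdot M^nH$.

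**An invariant nef class.** Since $H$ is big and $M^nH$ is nef, $\|M^nH\|=O(d_n)$. By zero entropy and Kronecker's theorem, the eigenvalues of $M$ on the lattice spanned by the $M^nH$ are zero or roots of unity. So for some $k$ and all large $n$, the class $M^{kn}H$ is a polynomial in $n$.

Its leading coefficient, rescaled, is a nonzero integral nef class $\theta$ with $M^k\theta=\theta$. As $(\sigma^k\theta)^2=\theta^2$ and $\ker\operatorname{pr}$ is negative definite, $\sigma^k\theta=\theta$. Thus
$$\Theta=\theta+\sigma\theta+\dots+\sigma^{k-1}\theta$$
is nef and $\sigma$-invariant.

**The case $\Theta^2>0$.** The class $\Theta$ is big and $\Theta\cdot\sigma^nH$ is constant, so $d_n$ is bounded. A large multiple of $\Theta$ defines an invariant linear system which maps the surface birationally into $\mathbb P^N$. This is case 1.

**The case $\Theta^2=0$.** Now $\theta^2=0$, and (H) gives $\sigma\theta=\theta$. The polynomial $M^{kn}H$ is not constant, since $(M^{kn}H)^2\ge1$. Hence $d_n$ grows at least linearly. Since relative canonical divisors are effective and $\sigma^nH$ is nef of canonical degree $-3$, we have $K_S\cdot M^nH\le-3$. Therefore $K_S\cdot\theta\le0$.

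If $K_S\cdot\theta<0$, Riemann–Roch shows that a multiple of $\theta$ moves. By (H), its moving part is proportional to $\theta$. It defines an invariant fibration over $\mathbb P^1$, with rational fibres by adjunction. Tsen's theorem gives the form in case 2. The $n$-th iterate is then given by a product of $n$ matrices whose entries have bounded degree in $u$, so $d_n=O(n)$.

If $K_S\cdot\theta=0$, Lemma 2.1 makes $\Phi$ an automorphism of a Sakai surface. Its action on the Picard group has infinite order, since $d_n$ is unbounded. By §2, we are in case 3 or case 4. These two cases exclude each other, because the fibre class of an invariant fibration is orthogonal to $\delta$, hence is a multiple of $\delta$. ∎

## 4. Invariant curves and irreducibility

From now on $(X,\Phi)$ is a discrete Painlevé equation. Put $F=K(X)$, and fix any extension of $\sigma$ to $L=\overline F$. We call an object *stable* if some positive power of $\sigma$ preserves it. Fix $\alpha$ with $\alpha^2<0$ such that some power of $\Phi$ acts as $T_\alpha$.

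A stable nef class in $\mathcal N(F)$ is orthogonal to $\delta$, hence proportional to it. By Lemma 2.1(b), $X$ is therefore determined by $(F,\sigma)$.

Let $\omega$ be a rational 2-form with divisor $-D$. Since $D$ is unique, $\sigma\omega\in K^*\omega$. Call an irreducible curve $C\subset X$ *null* if $\delta\cdot C=0$. Let $B$ be the union of the null curves, and put $U=X\setminus B$.

**Lemma 4.1.**

(a) *The stable curves are exactly the null curves, and there are at most eight. They are the components of $D$ together with a negative definite configuration $N$ of $(-2)$-curves disjoint from $D$.*

(b) *$\mathcal O(U)=K$.*

(c) *$L$ has no stable subfield that is finitely generated of transcendence degree one over $K$.*

*Proof.* (a) A linear relation among the classes of null curves gives nonzero effective divisors $Z\sim Z'$, supported on null curves and without common components. Then $Z^2=Z\cdot Z'\ge0$. By (H), $Z\sim m\delta$, contradicting $h^0(m\delta)=1$. So the null curves are linearly independent, and finite in number.

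They are permuted by $\Phi$, hence stable. Conversely, stable curves are null by (3). Formula (3) also places their classes in $\{\delta,\alpha\}^\perp$, which has rank eight.

The components of $D$ are null, and the other null curves are disjoint from $D$. By independence, the span of these others does not contain $\delta$, so it is negative definite. By adjunction they are $(-2)$-curves.

(b) A nonconstant $f\in\mathcal O(U)$ has its poles in $B$. All its level curves would then be null, contradicting (a).

(c) Let $E$ be such a field. Choose a smooth projective model of $EF$ with a morphism $g$ to $X$ and a morphism to the curve with function field $E$. The class of $g_*(\text{fibre})$ in $\operatorname{Pic}X$ is stable. So the images of all fibres are null, again contradicting (a). ∎

**Proof of Theorem B.** Let $K'\supset K$ be an algebraically closed difference field. Then $X_{K'}$ is a discrete Painlevé equation. Its null curves are finite in number, so they are defined over $K$.

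If a solution has transcendence degree one over $K'$, its Zariski closure over $K'$ is an invariant curve, hence a null curve. This proves the first assertion. It also proves:

> **(M)** A solution transcendental over $K$ is either transcendental over $K'$ or defined over $K'$.

By (M), a transcendental solution $p$ stays transcendental under an extension of transcendence degree one.

Consider an extension $\overline{K(w)}$ with $\sigma(w)=aw$, $a\in\mathcal G(K)$. Let $W$ be a generic point of $\mathcal G$ over $\Omega$. Extend $\sigma$ to $\overline{\Omega(W)}$ with $\sigma(W)=aW$. Then $p$ is transcendental over $K(W)$, and $c=W^{-1}w$ is fixed by $\sigma$. Adjoin the coordinates of $c$ one at a time. Each step has transcendence degree at most one, so $p$ is transcendental over $K(W,c)\supset K(w)$. Induction handles towers.

Finally, the tautological point of $X(F)$ is a transcendental solution. In cases 1–3 of Theorem A, every solution is reducible in at most two elementary steps. ∎

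## 5. Covers and periods

In this section, and in Propositions 6.1 and 6.2, we may assume $K=\mathbb C$. Indeed, the data descend to a countable algebraically closed difference subfield. This embeds in $\mathbb C$, and $\sigma$ extends to an abstract automorphism of $\mathbb C$. The algebraic conclusions, including those on étale covers, are unaffected by extensions of algebraically closed fields of characteristic zero.

**Proposition 5.1.** *Let $F\subset F'\subset L$ be a finite extension.*

(a) *$F'$ is stable if and only if it is the function field of a finite étale cover $U'\to U$.*

(b) *If $\sigma^mF'=F'$, then $(F',\sigma^m)$ defines a discrete Painlevé equation $X'$. The class $\delta$ pulls back to a positive multiple of $\delta'$, and $U'$ is the complement of a finite set in $X'\setminus B'$.*

(c) *The étale fundamental group of $U$ is finite.*

*Proof.* (a) The branch curves of a stable extension are stable, so they lie in $B$. Now apply purity of the branch locus. Conversely, $\pi_1(U)$ is finitely generated. There are thus finitely many unramified extensions of each degree, and $\sigma$ permutes them.

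(b) Contract $N$ to obtain a projective surface $Y$ with du Val singularities. The open set $Y^\circ=Y\setminus D$ contains no complete curve. Let $Y'$ be the normalization of $Y$ in $F'$, let $S$ be its minimal resolution, and let $g:S\to Y$ be the induced map. Then $\sigma^m$ acts on $S$.

The effective divisor $\theta=g^*D$ is nef and invariant, with $\theta^2=0$. Only finitely many curves are orthogonal to it: those contracted by $g$ and those lying over $D$.

Put $Z=-\operatorname{div}_S\omega$. Consider a curve of $Y'$ lying over a component of $D$ of multiplicity $\mu$, with ramification index $e$. Along it, $\omega$ has a pole of order $e(\mu-1)+1>0$. Along all other curves of $Y'$, it has order zero. Since $K_S$ is nef over $Y'$, the negativity lemma shows that $Z$ is effective. Since $\omega$ is regular on $X\setminus D$, its pull-back is regular on $g^{-1}(Y^\circ)$. Hence $Z$ is a nonzero effective anticanonical divisor supported in $\operatorname{supp}\theta$.

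It follows that $K_S\cdot\theta=0$ and that $S$ has Kodaira dimension $-\infty$. If $S$ were irrational, its Albanese fibration would contradict Lemma 4.1(c). So $S$ is rational.

Lemma 2.1 now gives a contraction $S\to X'$ to a Sakai surface on which $\sigma^m$ acts as an automorphism. It has finitely many null curves, so $h^0(j\delta')=1$ for all $j\ge1$. If the action on $\operatorname{Pic}X'$ had finite order, there would be an invariant ample class. Its push-forward to $X$ would be stable and of positive $\delta$-degree, which is impossible. Thus $X'$ is a discrete Painlevé equation.

Each curve contracted in $S\to X'$ is a $(-1)$-curve, so it meets the image of $Z$, and hence that of $\theta$. Being orthogonal to $\theta$, it lies in the image of $\operatorname{supp}\theta$. The final image of $\theta$ is a multiple of $D'$. Consequently $X'\setminus D'$ is the minimal resolution of the preimage $Y'^\circ$ of $Y^\circ$ in $Y'$. Since $Y'^\circ$ contains no complete curve, the exceptional locus of this resolution is exactly $N'$. This proves (b).

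(c) We compute topological Euler characteristics. Let $D'$ have $s$ components and $N'$ have $r$ components, so $s+r\le8$. Since $D'$ is connected and $b_1(D')\le2$, we have $0\le e(D')\le s+1$. Each connected component of $N'$ is a tree of rational curves. Therefore
$$e(Y'^\circ)=12-e(D')-r\in[3,12].\tag{4}$$

Suppose $U$ had an infinite strictly increasing tower of connected Galois étale covers. Let $Y_j^\circ$ be the corresponding normalizations of $Y^\circ$. The local fundamental group of each singular point of $Y^\circ$ is finite, so the orders of the inertia groups eventually stabilize. For large $j$, the map $Y_{j+1}^\circ\to Y_j^\circ$ is then a topological covering of degree at least two. Euler characteristics multiply in coverings, which contradicts (4). ∎

We record three consequences.

- There is a largest finite stable extension $\widetilde F$ of $F$. It is Galois over $F$ and is preserved by $\sigma$.
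- $H^1(U,\mathbb C)=0$.
- Every linear representation of $\pi_1(U)$ has finite image, because finitely generated linear groups are residually finite (Malcev).

We next need the period map of Looijenga and Sakai [L, S]. We give a proof that is uniform in the type of $D$. Let
$$\lambda:H^2_c(U,\mathbb Z)=H^2(X,B;\mathbb Z)\to H^2(X,\mathbb Z)=\operatorname{Pic}X$$
be the natural map. Its image is the lattice $B^\perp$ of classes orthogonal to all null curves. Its kernel is $H^1(B,\mathbb Z)=H^1(D,\mathbb Z)$. Put $P(c)=\int_U\omega\wedge c$.

**Lemma 5.2.** *There is an isomorphism of complex Lie groups $J\simeq\mathbb C/P(\ker\lambda)$ under which $\chi(\lambda(c))$ is the class of $P(c)$.*

*Proof.* Represent $c$ by an integral Čech cocycle $n_{ijk}$ that vanishes on the triple intersections meeting $B$. Since $H^2(\mathcal O_X)=0$, it is the coboundary of a holomorphic cochain $f_{ij}$. The functions $\exp(2\pi i f_{ij})$ define $\lambda(c)$. The restriction of $f_{ij}$ to $D$ is a cocycle, and its class $t(c)\in H^1(\mathcal O_D)$ satisfies $\chi(\lambda(c))=\exp(2\pi i\,t(c))$.

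Consider the isomorphisms
$$H^1(\mathcal O_D)\longrightarrow H^2(\mathcal O_X(-D))\xrightarrow{\ \omega\ }H^2(K_X)\simeq\mathbb C.$$
The first sends $t(c)$ to the class of $n_{ijk}$. In Dolbeault terms, the composite therefore sends $t(c)$ to $P(c)$, up to a universal nonzero constant. Finally, the kernel of $\exp(2\pi i\,\cdot):H^1(\mathcal O_D)\to J$ is $H^1(D,\mathbb Z)=t(\ker\lambda)$. ∎

This proof uses only that $X$ is rational, $D$ is anticanonical, and $N$ is a union of trees of rational curves disjoint from $D$.

**Lemma 5.3.** *No finite étale cover of $U$ carries a nonzero regular algebraic 1-form or vector field.*

*Proof.* By Proposition 5.1(b), it suffices to treat $U$ itself. Contraction with $\omega$ identifies vector fields with 1-forms. Let $\eta$ be a regular 1-form. By Lemma 4.1(b), $d\eta=c\,\omega$ for a constant $c$.

If $c\ne0$, then $\omega$ is exact and $P=0$. Lemma 5.2 gives $\chi(\delta)=0$, which is false. So $\eta$ is closed. Since $H^1(U,\mathbb C)=0$, Grothendieck's algebraic de Rham theorem gives $\eta=df$ with $f\in\mathcal O(U)=\mathbb C$. Thus $\eta=0$. ∎

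## 6. Absence of invariant structures

Let $T=\operatorname{Der}_K(F,L)$ be the generic tangent space of $X$, with its semilinear action of $\sigma$.

**Proposition 6.1.** *$T$ contains no stable line.*

*Proof.* The slope of a stable line transforms by a Möbius transformation over $F$, so it generates a finite stable extension. By Proposition 5.1, we may replace $X$ by a cover. The line then defines a stable foliation $\mathcal F$ on $X$. Its canonical class is stable, so $K_{\mathcal F}\cdot\delta=0$.

By Miyaoka's theorem [Br, Ch. 7], either $K_{\mathcal F}$ is pseudoeffective or the leaves of $\mathcal F$ are rational curves. In the second case, the field of rational first integrals contradicts Lemma 4.1(c).

So $K_{\mathcal F}$ has a Zariski decomposition, and both parts have $\delta$-degree zero. The positive part is a multiple of $\delta$ by (H). The negative part is supported on null curves. Hence the tangent line bundle of $\mathcal F$ is torsion on $U$. It becomes trivial on a finite étale cover of $U$, which then carries a nonzero regular vector field. This contradicts Lemma 5.3. ∎

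We will use the following consequence of a theorem of Loray, Pereira and Touzet [LPT, Theorem E]. An irregular flat meromorphic $\mathfrak{sl}_2$-connection on a complex projective manifold satisfies at least one of these conditions:

- **(i)** After a generically finite cover, it preserves a rational line subbundle.
- **(ii)** It is projectively birationally equivalent to the pull-back of a meromorphic connection on a curve under a rational map.

**Proposition 6.2.** *There is no stable affine connection on $X$ with Christoffel symbols in $L$.*

*Proof.* Let $\nabla$ be one. Its Christoffel symbols generate a finite stable extension, so we may assume that $\nabla$ is rational on $X$. Its polar curves are stable. Hence $\nabla$ is regular on $U$.

Write $\nabla\omega=\eta\otimes\omega$. If $\eta\ne0$, its kernel is a stable line. So $\nabla\omega=0$, and the curvature has the form $\omega\otimes R$ with $R\in\mathfrak{sl}(T)$. If $R\ne0$, its one or two eigenlines are stable. So $R=0$. Thus, in a rational frame of area one, $\nabla$ is a flat $\mathfrak{sl}_2$-connection.

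We claim that $\nabla$ has regular singularities. For a trace-free connection, this depends only on the projective connection. Suppose that $\nabla$ is irregular.

In case (i), the set of lines in $T$ preserved by $\nabla$ is nonempty, and a power of $\sigma$ permutes it. By Proposition 6.1 this set is infinite. Three such lines trivialize the projective connection over a finite extension of $F$. So $\nabla$ has regular singularities, a contradiction.

In case (ii), the map $f$ to the curve is nonconstant, and the curve is $\mathbb P^1$ because $X$ is rational. The connection on $\mathbb P^1$ has a projectively irregular point, which we place at $\infty$. Then $\nabla$ is irregular along every polar curve of $f$. All these curves lie in $B$, contradicting $\mathcal O(U)=\mathbb C$. This proves the claim.

The monodromy of $\nabla$ on $U$ is finite by §5. By Deligne's Riemann–Hilbert correspondence [D], $\nabla$ is algebraically trivial on a finite étale cover of $U$. Its horizontal vector fields contradict Lemma 5.3. ∎

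**Proposition 6.3.**

(a) *The group $\operatorname{Aut}_K(X)$ is finite.*

(b) *A derivation $\partial$ of $K$ that commutes with $\sigma$ and satisfies (2) has no extension to $F$ commuting with $\sigma$.*

*Proof.* We first prove an auxiliary statement. Let $\tau$ be a semilinear automorphism of $X$ acting on $\operatorname{Pic}X$ as $T_\beta\neq1$. It permutes the null curves, so $\beta\in B^\perp$ by (3).

> **(R)** The triple $(J,\chi(\delta),\chi(\beta))$ is not defined over a subfield of $K$ fixed pointwise by $\tau$.

Suppose it is. Then the action of $\tau$ on $J(K)$ is the action on coordinates followed by an algebraic group automorphism $a$. By (3),
$$a\,\chi(\delta)=\chi(\delta),\qquad a\,\chi(\beta)=\chi(\beta)-\beta^2\chi(\delta).$$
The multiples of $\chi(\delta)$ are Zariski dense in $J$, so $a=1$. Then $\beta^2\chi(\delta)=0$, which is impossible. This proves (R).

(a) The kernel of $\operatorname{Aut}_K(X)\to O(\operatorname{Pic}X)$ is an algebraic group. Its Lie algebra is zero by Lemma 5.3, so it is finite. The image contains no nontrivial translation by (R), so it is finite too.

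(b) Let $\tilde\partial$ be such an extension. The curves whose local rings are not preserved by $\tilde\partial$ form a finite invariant set, so they lie in $B$. By normality, $\tilde\partial$ preserves $\mathcal O_U$. The Lie derivative of the relative form $\omega$ along $\tilde\partial$ is therefore $\kappa\omega$, with $\kappa\in\mathcal O(U)=K$.

These data are defined over a differential subfield of $K$ that is differentially finitely generated over $\mathbb Q$. By Seidenberg's embedding theorem [Se], this subfield is isomorphic to a field of meromorphic functions of $t$ on a disc, with $\partial=d/dt$. After shrinking the disc, we get a topologically trivial holomorphic family $(X_t,B_t)$ with forms $\omega_t$. The derivation $\tilde\partial$ becomes a holomorphic vector field on the family of open surfaces $U_t$, lifting $d/dt$.

Transport a compact 2-cycle by the local flow of this vector field. Its period satisfies $P_t'=\kappa(t)P_t$. So the period homomorphisms $P_t$ are all proportional. By Lemma 5.2, the triples $(J_t,\chi_t(\delta),\chi_t(\alpha))$ are all isomorphic.

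It follows that $(J,\chi(\delta),\chi(\alpha))$ is defined over the algebraically closed field $\ker\partial$. We check this in each case.

- For $\mathbb G_a$, normalize $\chi(\delta)=1$. Then $\chi_t(\alpha)$ is constant.
- For $\mathbb G_m$, the coordinates of the two points take finitely many values, so they are constant.
- For an elliptic curve, the $j$-invariant is constant. In a Weierstrass model over $\ker\partial$, the coordinates of the two points again take finitely many values, so they are constant.

By (2), this contradicts (R) for a power of $\Phi$. ∎

## 7. The Galois group

Let $\mathfrak m$ be the maximal ideal of $X_L$ at the tautological point $p\in X(L)$, and put $\mathcal O_k=\mathcal O_{X_L,p}/\mathfrak m^{k+1}$. The local ring is a localization of $L\otimes_KF$, so $\sigma$ acts on $\mathcal O_k$. In local coordinates $u=(u_1,u_2)$ centred at $p=(x,y)$, the action is
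$$\sigma(u)=\varphi(p+u)-\varphi(p).\tag{5}$$

A *frame* is an isomorphism $\mathcal O_k\simeq L[u]/(u)^{k+1}$. Let $\Gamma_k$ be the algebraic group over $\mathbb Q$ of $k$-jets of coordinate changes. Each finite-dimensional rational representation of $\Gamma_k$ gives an associated $L$-vector space with an action of $\sigma$. We call these *natural spaces*. Examples are $\mathfrak m/\mathfrak m^2=T^*$ and $\mathfrak m/\mathfrak m^{k+1}$.

Define $G_k\subset\operatorname{Aut}_L\mathcal O_k$ as the group preserving every stable subspace of every natural space. This is the intrinsic Galois group, in the style of Katz, of the $k$-th variational equation. Let $\Sigma_k\subset\operatorname{Aut}_L\mathcal O_k$ be the group of $k$-jets preserving $\omega$.

**Theorem 7.1.** *For all $k\ge1$, $G_k\supset\Sigma_k$.*

*Proof.* We begin with a reduction of Kolchin type. By noetherianity and the use of exterior powers, $G_k$ is the stabilizer of a single stable line $\ell$ in a natural space. In a frame, $\sigma^m=a_m\sigma_0^m$, where $a_m\in\Gamma_k(L)$ and $\sigma_0$ acts on coefficients.

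If $\sigma^m\ell=\ell$, the orbit $\Gamma_k\ell$ is preserved by $\sigma_0^m$. It is therefore defined over the algebraically closed field $L_0$ of $\sigma$-periodic elements of $L$, and it has an $L_0$-point. Change the frame so that $\ell$ is this point. Then $G_k$ is defined over $L_0$, and $a_m\in G_k$ for all sufficiently divisible $m$. Hence:

> **(K)** If $G_k$ permutes a finite set of subspaces defined over $L_0$, each of them is stable.

Suppose the image of $G_k$ in $\mathrm{GL}(T)$ does not contain $\mathrm{SL}_2$. Then its identity component is solvable, so it has a finite orbit of lines defined over $L_0$. This contradicts (K) and Proposition 6.1. So the image contains $\mathrm{SL}_2$, which settles $k=1$.

Let $k\ge2$, and let $G_k^+$ be the kernel of $G_k\to\mathrm{GL}(T)$. The $(k-1)$-jet of $\omega$ spans a stable line, so $G_k$ preserves it up to a scalar. Therefore $G_k^+$ lies in the unipotent radical $\Sigma_k^+$ of $\Sigma_k$. In formal Darboux coordinates,
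$$\operatorname{Lie}\Sigma_k^+=\operatorname{Sym}^3\oplus\dots\oplus\operatorname{Sym}^{k+1},$$
where $\operatorname{Sym}^d$ is the space of Hamiltonians of degree $d$ and the bracket is the truncated Poisson bracket. The image of $G_k^+$ in the group of 2-jets is an $\mathrm{SL}_2$-submodule of $\operatorname{Sym}^3$. So it is zero or all of $\operatorname{Sym}^3$.

If it is zero, then $G_k$ acts on $\mathfrak m/\mathfrak m^3$ through a reductive group. By (K), $\mathfrak m^2/\mathfrak m^3$ has a stable complement. A complement has a unique basis $u_i+\frac12\sum\gamma^i_{jl}u_ju_l$ with $\gamma^i_{jl}=\gamma^i_{lj}$, and these coefficients transform as Christoffel symbols. Thus Proposition 6.2 gives
$$\mathfrak m^2/\mathfrak m^3\ \text{ has no stable complement in }\ \mathfrak m/\mathfrak m^3.\tag{6}$$

So $G_k^+$ maps onto $\operatorname{Sym}^3$. By irreducibility, $\{\operatorname{Sym}^3,\operatorname{Sym}^d\}=\operatorname{Sym}^{d+1}$. Hence $\operatorname{Sym}^3$ is the abelianization of the nilpotent Lie algebra $\operatorname{Lie}\Sigma_k^+$, and $G_k^+=\Sigma_k^+$. Finally, an element of $G_k$ with linear part in $\mathrm{SL}_2$ preserves $\omega$ exactly. Thus $G_k\supset\Sigma_k$. ∎

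## 8. Proof of Theorem C

**Part 1.** Suppose the family is dependent, and pass to a minimal dependent subfamily. It has $n\ge3$ members. Replace $K$ by $\overline{K(p_4,\dots,p_n)}$. Then any two of $p_1,p_2,p_3$ are independent. By (M), the third is algebraic over them. Put $L=\overline{K(p_1,p_2,p_3)}$.

The Zariski closure of $(p_1,p_2,p_3)$ over $K$ is generically étale over each $X_i\times X_j$. Let $\widehat X_i$ be the formal neighbourhood of $p_i$ in $(X_i)_L$. The closure is then formally the graph of a $\sigma$-equivariant map
$$\mu:\widehat X_1\times\widehat X_2\to\widehat X_3,$$
and both $\mu_1=\mu(\cdot,p_2)$ and $\mu_2=\mu(p_1,\cdot)$ are isomorphisms. As in the construction of the connection of a 3-web, put
$$s=\mu\circ(\mu_1^{-1},\mu_2^{-1}):\widehat X_3\to\widehat X_3.$$
This map commutes with $\sigma$, and its linear part is multiplication by 2. So $s^*$ acts by 2 on $\mathfrak m/\mathfrak m^2$ and by 4 on $\mathfrak m^2/\mathfrak m^3$. Its 2-eigenspace in $\mathfrak m/\mathfrak m^3$ is a stable complement to $\mathfrak m^2/\mathfrak m^3$.

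But $p_3$ is transcendental over $K'=\overline{K(p_1)}$, and $L=\overline{K'(p_3)}$. This contradicts (6) for the equation $X_3$ over $K'$.

**Part 2.** Two images of one solution are clearly dependent. Conversely, if $p_1$ and $p_2$ are dependent, (M) gives $\overline{K(p_1)}=\overline{K(p_2)}$. In this field, let $\widetilde F_i$ be the largest finite stable extension of $K(p_i)$. The compositum $\widetilde F_1\widetilde F_2$ is a finite stable extension of both $K(p_1)$ and $K(p_2)$. Hence $\widetilde F_1=\widetilde F_2$.

By Proposition 5.1, this field defines a discrete Painlevé equation $\widetilde X$, and it is Galois over each $K(p_i)$. Its tautological point is the required solution.

**Part 3.** Let $p_2$ and $p_2'$ be transcendental solutions of $X_2$ that are dependent on $p_1$. The isomorphism $K(p_2)\simeq K(p_2')$ extends to their maximal extensions unramified over $U_2$. By Part 2, both of these are $\widetilde F_1$.

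We obtain a $K$-automorphism of $\widetilde F_1$ taking $p_2$ to $p_2'$. It preserves the ray of $-K_{\widetilde X}$, by Proposition 5.1(b) and the uniqueness of the Sakai model. By Lemma 2.1(b), it is an automorphism of $\widetilde X$. So there are at most $|\operatorname{Aut}_K\widetilde X|$ such solutions. This number depends only on $X_1$, and it is finite by Proposition 6.3(a). ∎

## 9. Proof of Theorem D

**Proposition 9.1.** *If $p=(x,y)$ is transcendental over $K$, then the coordinates of $p,\partial p,\partial^2p,\dots$ are algebraically independent over $K$.*

*Proof.* Identify $F$ with $K(p)$. Suppose the assertion fails, and let $k\ge1$ be minimal such that the coordinates of $p,\dots,\partial^kp$ are dependent.

*Step 1: the ring of jets.* Let $R=L[v_1,\dots,v_k]$, where each $v_j$ is a pair of indeterminates of weight $j$, standing for $\partial^jp$. Differentiating (1) defines an automorphism of $R$:
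$$\sigma(v_j)=Av_j+b_j.\tag{7}$$
Here $A\in\mathrm{GL}_2(F)$ is the Jacobian matrix of $\varphi$, and $b_j\in F[v_1,\dots,v_{j-1}]^2$ has weight at most $j$. The evaluation map $R\to\Omega$ commutes with $\sigma$, and its kernel $I$ is nonzero.

Terms of (7) that involve derivatives of the coefficients of $\varphi$ have weight less than $j$. So the associated graded ring $\operatorname{gr}R$ is the coordinate ring of the space of $k$-jets of arcs through $p$, with the action of $\sigma$ induced by (5). Its graded pieces are natural spaces. By Theorem 7.1, their stable subspaces are $\Sigma_k$-invariant.

The group $\Sigma_k$ acts transitively on the jets with $v_1\ne0$. To see this, use Darboux coordinates. After a linear change of determinant one, such an arc is $(f(t),g(t))$ with $f'(0)\neq0$. It is the image of $(t,0)$ under the area-preserving map
$$(u_1,u_2)\mapsto\big(f(u_1),\ g(u_1)+u_2/f'(u_1)\big).$$
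Hence every proper invariant closed set of jets lies in $\{v_1=0\}$, which has codimension two.

*Step 2: solving for the top derivative.* Apply this to the zero set of $\operatorname{gr}I$. We get
$$\dim R/I=\dim(\operatorname{gr}R/\operatorname{gr}I)\le2k-2.$$
By minimality of $k$, it follows that $\partial^kp$ is algebraic over
$$E=F(\partial p,\dots,\partial^{k-1}p)\simeq F(v_1,\dots,v_{k-1}).$$
Both $E$ and $E(\partial^kp)$ are difference fields. Let $h\in E^2$ be the trace of $\partial^kp$ down to $E$, divided by the degree of the extension. Since (7) is affine in $v_k$,
$$\sigma(h)=Ah+b_k.\tag{8}$$

Let $Q\in F[v_1,\dots,v_{k-1}]$ be the least common denominator of the entries of $h$. By (8), $\sigma(Q)\in F^*Q$. So the top-weight part of $Q$ spans a stable line, and its zero set is $\Sigma_k$-invariant. There is no invariant hypersurface, so $Q\in F^*$. Thus $h$ is polynomial.

*Step 3: the order is one.* Let $\xi\in(\operatorname{gr}R)^2$ be the top-weight part of $v_k-h$. It is nonzero and has weight at least $k$. By (7) and (8), $\sigma(\xi)=A\xi$.

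The linear map $\mathfrak m/\mathfrak m^2\to\operatorname{gr}R$, $u_i\mapsto\xi_i$, therefore has a stable graph. By Theorem 7.1, $\xi$ is a $\Sigma_k$-equivariant map from jets of arcs to tangent vectors. Its value at the arc $(t,0)$ is fixed by the shears $(u_1,u_2)\mapsto(u_1+cu_2,u_2)$. So this value is a multiple of the velocity of the arc. By transitivity, $\xi$ is a scalar multiple of $v_1$. Hence $k=1$.

Now $h\in F^2$. Equation (8) says that $\tilde\partial(x,y)=h$ defines an extension of $\partial$ to $F$ that commutes with $\sigma$. This contradicts Proposition 6.3(b). ∎

**Lemma 9.2.** *Let $K'\subset K''$ be algebraically closed difference subfields of $\Omega$, with $\partial K'\subset K'$ and $\operatorname{trdeg}_{K'}K''$ finite. Then the algebraically closed differential field generated by $K''$ is the union of a tower of elementary extensions of $K''$.*

*Proof.* Let $t$ be a transcendence basis of $K''/K'$. The derivative of any element of $K''$ is an affine-linear function of $\partial t$ over $K''$. In particular,
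$$\sigma(\partial t)=\partial(\sigma t)=A\,\partial t+b,$$
with $A$ and $b$ over $K''$. The matrix $A$ is invertible because $\sigma t$ is also a transcendence basis. So $\overline{K''(\partial t)}$ is an elementary extension of $K''$, for the affine group. It contains $\partial K''$ and has finite transcendence degree over $K'$. Now iterate. ∎

**Proof of Theorem D.** By Theorem C, $p_n$ is transcendental over $K(p_1,\dots,p_{n-1})$. Let $M_0$ be the algebraically closed differential field that this field generates. By Lemma 9.2 and Theorem B, $p_n$ is transcendental over $M_0$.

By Zorn's lemma, choose an algebraically closed $(\sigma,\partial)$-subfield $M\supset M_0$ of $\Omega$ that is maximal among those over which $p_n$ is transcendental. By Theorem B and Lemma 9.2, $M$ has no proper elementary extension in $\Omega$.

Proposition 9.1, applied over $M$, shows that $x_n$ and $y_n$ are differentially independent over $M$. They remain so over the field of all elements of $\Omega$ that are differentially algebraic over $M$. This is an algebraically closed $(\sigma,\partial)$-field, so it equals $M$ by maximality. Therefore $M\supset K^{\rm cl}$.

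Thus $x_n$, $y_n$ and all their derivatives are algebraically independent over a field containing $K^{\rm cl}$ and all derivatives of $p_1,\dots,p_{n-1}$. Induction on $n$ completes the proof. ∎
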